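# Sampling edge colorings with $(1+o(1))d$ colors, and the $\Delta+2$ threshold on line graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time sampler and an FPRAS for the proper $q$-edge-colorings of every simple graph of maximum degree $d$ when $q\ge d+Cd^{8/9}$. Earlier results for general graphs needed more than $2d$ colors, and at least $d$ colors are necessary. The sampler is the Kempe flip dynamics. We also prove that single-site Glauber dynamics has spectral gap at least $1/(6n)$ on every $n$-vertex line graph of sufficiently large maximum degree $\Delta$ when $q\ge\Delta+2$.

## 1. Introduction

Let $G$ be a simple graph with $n\ge1$ edges, vertex degrees $d_x$, and maximum degree $d$. Its line graph has $n$ vertices and maximum degree
$$\Delta=\max_{xy\in E(G)}(d_x+d_y-2)\le 2d-2 .$$
Let $\Omega$ be the set of proper $q$-colorings of the line graph, that is, the proper $q$-edge-colorings of $G$.

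A *pair* is a set $p$ of two colors. A *$p$-component* of $\sigma\in\Omega$ is the edge set of a connected component of the subgraph formed by the edges with colors in $p$. It is a nonempty path or a cycle. *Switching* it exchanges its two colors.

We study two Markov chains on $\Omega$.

* **Glauber dynamics** $P_{\rm GL}$ picks a uniform edge and gives it a uniform color among those not used on adjacent edges.
* **Flip dynamics** $P_{\rm flip}$ picks a uniform edge $e$ and a uniform color $c$. If $c\ne\sigma_e$, it switches the $\{\sigma_e,c\}$-component $\Pi$ containing $e$ with probability $1/(2|\Pi|)$. This is a chain of Vigoda's type [15], with no cutoff on $|\Pi|$.

Both chains are symmetric and have nonnegative spectrum. A spectral gap $\gamma$ therefore gives mixing time $O(\gamma^{-1}(n\log q+\log(1/\delta)))$ at total variation error $\delta$, from every starting state.

### Previous results

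Abdolazimi, Liu and Oveis Gharan [1] proved rapid mixing of Glauber dynamics for $q\ge(10/3+o(1))d$. Wang, Zhang and Zhang [18] reached $q\ge\Delta+O(\Delta/\log\Delta)$, with gap $\Omega(n^{-10/9})$ and mixing time $O_\Delta(n\log n)$.

The best previous result is due to Haqi [10]. For $q\ge\Delta+5$, he proves that the gap is at least $(q-\Delta-4)/(qn)$ and the mixing time is $O_\Delta(n\log n)$. He leaves the conjectured threshold $q=\Delta+2$ open. For vertex colorings of arbitrary graphs, Yang [19] has reached $(1+1/e+o(1))\Delta$.

On $d$-regular graphs, all these results require $q>2d$. Below $2d$, rapid mixing is known on trees [3, 6, 16], but there are two obstacles in general. Glauber dynamics can be reducible (see [18]), and weak spatial mixing fails on trees when $q\le2d-2$ [5]. Whether $q\approx2d$ is the threshold for efficient sampling is stated as an open problem in [5].

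### New results

**Theorem 1.** There are absolute constants $C,\gamma_0>0$ such that, for every simple graph $G$ and every
$$q\ \ge\ d+C\,d^{8/9},$$
flip dynamics has spectral gap at least $\gamma_0(1-d/q)^3/n$. In particular, its mixing time is $O(d^{1/3}n^2\log q)$, and there is an FPRAS for the number of proper $q$-edge-colorings.

There is no assumption on girth and no relation between $d$ and $n$. On line graphs of regular graphs, the theorem needs $(\frac12+o(1))\Delta$ colors, half as many as [10, 18]. The leading term is optimal, since $\Omega$ is empty when $q<d$.

**Theorem 2.** There is an absolute constant $q_0$ such that, for every simple graph $G$ and every $q\ge\max\{\Delta+2,q_0\}$, Glauber dynamics has spectral gap at least $1/(6n)$. In particular, its mixing time is $O(n^2\log q)$.

This proves the $\Delta+2$ polynomial-mixing conjecture for line graphs, apart from finitely many pairs $(\Delta,q)$. The threshold is exact: for a star with $q=\Delta+1$ edges, the chain cannot move.

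Both theorems concern ordinary colorings. We do not prove list versions, or $O(n\log n)$ mixing, in the new ranges.

### Method and credit

We use the discrete Bochner method [2], in the projection form of Chen and Liu [4]. Haqi [10] showed that, in the Bochner expansion for single-edge recolorings, an edge with $\ell$ available colors contributes at least $\ell-4$ times its energy.

When $q<2d$, an edge may have no alternative color. We therefore add Kempe switches to the generator at a low rate. Switches on disjoint pairs commute, which gives further nonnegative terms in the expansion. Combined with a short recoloring argument in the style of Vizing, these terms let us treat every edge as having many available colors. Canonical paths [11] then show that the errors caused by the added switches are small.

We also use the two-color update of Wang, Swendsen and Kotecký [17]. Grouping Bochner terms by color appears, in other forms, in [13, 19].

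We quote three classical facts.

* **(A)** A $(d+1)$-edge-coloring exists and can be found in polynomial time (Vizing's theorem). If $q\ge\chi'(G)+2$, any two $q$-edge-colorings are connected by switches (Mohar [14]). Thus flip dynamics is irreducible for $q\ge d+3$.
* **(B)** Glauber dynamics is irreducible for $q\ge\Delta+2$ [9].
* **(C)** The operator $\sum_{i=2}^q(1\ i)$ on the regular representation of $S_q$ has integer eigenvalues [7].

## 2. Switches as projections

For functions on $\Omega$ we use the inner product $\langle f,g\rangle=\sum_\sigma f(\sigma)g(\sigma)$.

Let $p$ be a pair and $\Pi$ a nonempty set of edges. The map $T_{p,\Pi}$ switches $\Pi$ if it is a $p$-component, and otherwise does nothing. It is an involution of $\Omega$ and acts on functions by composition. Hence
$$D_{p,\Pi}=\tfrac12(I-T_{p,\Pi})$$
is an orthogonal projection. The value $D_{p,\Pi}f(\sigma)$ is zero unless $\Pi$ is a $p$-component of $\sigma$. Write $D_{p,e}=D_{p,\{e\}}$. A proper recoloring of one edge is the same as a switch of a one-edge component.

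The projections $D_{p,\Pi}$ and $D_{p',\Pi'}$ **commute** if $p=p'$, if $p\cap p'=\emptyset$, or if $\Pi$ and $\Pi'$ have no common vertex. In each case, neither switch affects whether the other is possible.

If positive semidefinite operators $X,Y$ commute, then $\langle Xf,Yf\rangle\ge0$. If they are commuting orthogonal projections, then $\langle Xf,Yf\rangle=\|XYf\|^2$.

Let $M_x=M_x(\sigma)$ be the set of colors missing at the vertex $x$. For distinct vertices $x,y$, put
$$s_{p,xy}=|(M_x\cap M_y)\setminus p|.$$
When $xy$ is an edge, we call these colors its *spare colors* with respect to $p$. The function $s_{p,xy}$ is invariant under switches of $p$-components.

Given $f$, let $u_{e,c}(\sigma)=\frac12(f(\sigma)-f(\sigma^{e\to c}))$ if $c$ is missing at both ends of $e$, and let $u_{e,c}(\sigma)=0$ otherwise. Thus $u_{e,c}(\sigma)=D_{\{\sigma_e,c\},e}f(\sigma)$ for $c\ne\sigma_e$. We need two facts from the computation in [10]. Sums over $c\ne c'$ and $e\ne e'$ are ordered.

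The first is
$$\sum_{\sigma,e}\ \sum_{c\ne c'}u_{e,c}u_{e,c'}=\frac12\sum_{p,e}\langle s_{p,e},(D_{p,e}f)^2\rangle. \tag{1}$$
To prove it, group the terms by triples of colorings that differ only at $e$. If $f$ takes the values $f_1,f_2,f_3$ on such a triple, the triple contributes $\frac14\sum_{i<j}(f_i-f_j)^2$ to the left side. Two colorings related by $T_{p,\{e\}}$ lie in exactly $s_{p,e}$ triples.

For the second, consider two legal recolorings of distinct edges at a vertex $x$. Their pairs intersect only when their new colors agree, and then the pairs share exactly one color. These *collision terms* satisfy
$$\sum_{\substack{e,e'\ni x\\ e\ne e'}}u_{e,c}u_{e',c}=\Big(\sum_{e\ni x}u_{e,c}\Big)^2-\sum_{e\ni x}u_{e,c}^2\ \ge\ -\sum_{e\ni x}u_{e,c}^2 . \tag{2}$$

## 3. Proof of Theorem 1

### 3.1 Setup

Put $\kappa=(1-d/q)^{-3}\ge1$. The ratio $q/\kappa^3=(q-d)^9/q^8$ is at least $C^9/2^8$ if $q\le2d$, and at least $C/2^9$ otherwise. By choosing $C$ large, we may therefore assume
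$$q\ge C_0\kappa^3, \tag{3}$$
where $C_0$ is as large an absolute constant as we wish. The constants in $O(\cdot)$, $\lesssim$ and $\gtrsim$ are absolute and do not depend on $C_0$.

For each pair $p$, define
$$L_p=\sum_eD_{p,e},\qquad K_p=\sum_\Pi\frac{D_{p,\Pi}}{|\Pi|},\qquad H_p=I-\prod_\Pi(I-D_{p,\Pi}).$$
The operator $I-H_p$ averages over independent fair switches of all $p$-components. So $H_p$ is an orthogonal projection, and $H_pD_{p,\Pi}=D_{p,\Pi}$.

Fix a linear order on edge sets, and put
$$\widetilde D_{p,\Pi}=D_{p,\Pi}\prod_{\Pi'<\Pi}(I-D_{p,\Pi'}).$$
These are orthogonal projections with $\widetilde D_{p,\Pi}\preceq D_{p,\Pi}$ and $\sum_\Pi\widetilde D_{p,\Pi}=H_p$.

For families $(X_p)$ and $(Y_p)$ and a fixed function $f$, write
$$X=\sum_pX_p,\qquad \mathcal E_X=\langle f,Xf\rangle,\qquad [X,Y]_j=\sum_{(p,p'):\,|p\cap p'|=j}\langle X_pf,Y_{p'}f\rangle .$$
Finally, put
$$h_p(g)=\sum_{p':\,p'\cap p=\emptyset}\|H_{p'}g\|^2 .$$
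Operators belonging to disjoint pairs commute, so
$$[L,H]_0=\sum_{p,e}h_p(D_{p,e}f),\quad [K,H]_0=\sum_{p,\Pi}\frac{h_p(D_{p,\Pi}f)}{|\Pi|},\quad [H,H]_0=\sum_{p,\Pi}h_p(\widetilde D_{p,\Pi}f). \tag{4}$$

### 3.2 Creating spare colors

The first lemma says that a function cannot be concentrated on colorings with few spare colors unless $h_p$ is large.

**Lemma 3.** There is an integer $m\gtrsim q/\kappa$, with $m\ge4$, such that the following holds. For every pair $p$, all distinct vertices $x,y$, and every $g:\Omega\to\mathbb R$, writing $s=s_{p,xy}$,
$$\|g\mathbf 1_{s<m}\|^2\le2^{-m}\|g\|^2+O(\kappa/q^2)\,h_p(g), \tag{5}$$
$$\|g\|^2\lesssim\frac\kappa q\Big(\langle s,g^2\rangle+\frac1q\,h_p(g)\Big). \tag{6}$$

*Proof.* For a pair $p'$, let $T_{p'}^x$ switch the $p'$-component containing the vertex $x$, if there is one. This is an involution of $\Omega$, and it fixes every function in the range of $I-H_{p'}$. Hence
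$$\|g-T^x_{p'}g\|\le2\|H_{p'}g\|. \tag{7}$$

For an ordered triple $(a,b,c)$ of distinct colors outside $p$, put
$$\sigma'=T^x_{\{a,c\}}\sigma,\qquad \sigma''=T^x_{\{b,c\}}\sigma'.$$
Call the triple *successful for $\sigma$* if $b$ is missing at both $x$ and $y$ in $\sigma''$.

Every vertex misses at least $r=q-d-2$ colors outside $p$. By (3), $r\ge(q-d)/2$, so $r^3\ge q^3/(8\kappa)$. Fix an integer $1\le j\le r/2$ and a coloring $\sigma$ with $s(\sigma)<j$. Choose colors outside $p$ as follows.

1. Choose $b\in M_y\setminus M_x$, in at least $r/2$ ways. Let $xz$ be the edge of color $b$ at $x$.
2. Choose $c\in M_z$, in at least $r$ ways.
3. Choose $a\in M_x\setminus\{c\}$, in at least $r-1$ ways.

The three colors are distinct. If $c\in M_x$, then $\sigma'=\sigma$. Otherwise, the $\{a,c\}$-component at $x$ is a path starting at $x$, and switching it makes $c$ missing at $x$. The color $c$ stays missing at $z$ unless $z$ is the other end of this path.

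Since $G$ is simple, different colors $b$ give different vertices $z$. So the exception excludes at most one $b$ for each $(a,c)$. In all other cases, the second switch just recolors $xz$ from $b$ to $c$, and the triple is successful. By (3), the number of successful triples is therefore at least
$$\tfrac12r^2(r-1)-q^2\gtrsim q^3/\kappa .$$

Sum the inequality
$$g(\sigma)^2\le3(g(\sigma)-g(\sigma'))^2+3(g(\sigma')-g(\sigma''))^2+3g(\sigma'')^2$$
over all $\sigma$ with $s(\sigma)<j$ and all successful triples. For a fixed triple, the maps $\sigma\mapsto\sigma'$ and $\sigma\mapsto\sigma''$ are bijections. By (7), the two difference terms contribute $O(q)\,h_p(g)$.

Only three colors are involved, so $s(\sigma'')<j+3$. Moreover, $b$ is one of the colors counted by $s(\sigma'')$. Thus each coloring occurs as $\sigma''$ at most $(j+3)q^2$ times. For an absolute constant $C_1\ge2$, we obtain
$$\|g\mathbf 1_{s<j}\|^2\le\frac{C_1\kappa j}{q}\|g\mathbf 1_{s<j+3}\|^2+\frac{C_1\kappa}{q^2}h_p(g). \tag{8}$$

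Take $m=\lfloor q/(8C_1\kappa)\rfloor$. By (3), $m\ge4$ and $m\gtrsim q/\kappa$. Also $4m\le(q-d)/4\le r/2$. Apply (8) for $j=m,m+3,\dots,4m-3$. In each of these $m$ steps the first coefficient is at most $1/2$, which proves (5).

Finally, (6) follows from (5) and $\|g\mathbf 1_{s\ge m}\|^2\le\langle s,g^2\rangle/m$. ∎

### 3.3 Two canonical path estimates

Let $\bar s_{p,\Pi}$ be the average of $s_{p,e}$ over $e\in\Pi$. Let $F_{p,\Pi}$ be the set of colorings in which $s_{p,e}\ge m$ for every $e\in\Pi$.

**Lemma 4.** For every $f$,
$$\sum_{p,\Pi}\langle\bar s_{p,\Pi},(D_{p,\Pi}f)^2\rangle\lesssim q\,\mathcal E_K, \tag{9}$$
$$\sum_{p,\Pi}\frac1{|\Pi|}\|\mathbf 1_{F_{p,\Pi}}D_{p,\Pi}f\|^2\lesssim\kappa^3\,\mathcal E_L. \tag{10}$$

*Proof.* The quantity $4\mathcal E_K$ is the sum of $(f(\tau)-f(\tau'))^2/|\Pi'|$ over all directed switches $\tau\to\tau'$, where $\Pi'$ is the switched component. The same sum over one-edge switches is $4\mathcal E_L$.

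*Proof of (9).* Take a coloring $\sigma$, a $p$-component $\Pi$, an edge $e\in\Pi$, and a spare color $c$ of $e$. Go from $\sigma$ to $T_{p,\Pi}\sigma$ by the following route.

1. Recolor $e$ with $c$.
2. Switch each of the at most two components of $\Pi\setminus\{e\}$.
3. Give $e$ its final color in $p$.

The route has at most four steps. Give it weight $1/|\Pi|$. By Cauchy–Schwarz, it suffices to show that the routes using a given switch $\tau\to\tau'$ of a component $\Pi'$ have total weight $O(q/|\Pi'|)$. Each such route has $|\Pi|\ge|\Pi'|$, so it is enough to show that there are $O(q)$ of them.

If the switch is the first or last step, it determines $e$, $c$, and one color of $p$. The other color of $p$ then determines the route.

If it is a middle step, it determines $p$, and $e$ meets an end of the path $\Pi'$. This leaves at most $2d$ choices for $e$. Then $c=\tau_e$, and $\Pi$ is the component containing $e$ in $\tau^{-1}(p)\cup\{e\}$. The coloring $\sigma$ agrees with $\tau$ outside $\Pi$ and has two possible restrictions to $\Pi$. This proves (9).

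*Proof of (10).* Let $\Pi$ be a $p$-component of $\sigma\in F_{p,\Pi}$. List its edges $e_1,\dots,e_k$ in order along the path or cycle. Choose spare colors $c_1,\dots,c_k$ of these edges successively and uniformly, subject to $c_i\notin\{c_1,c_{i-1}\}$ for $i\ge2$. Each choice has at least $m-2\ge m/2$ options.

To *park* $e_i$ is to give it the color $c_i$. To *finish* $e_i$ is to give it its color in $T_{p,\Pi}\sigma$. If $k=1$, park and then finish $e_1$. Otherwise use this route.

1. Park $e_1$, then park $e_2$.
2. For $i=3,\dots,k$, park $e_i$ and then finish $e_{i-1}$.
3. Finish $e_k$, then finish $e_1$.

Adjacent parked edges have different colors, and a finished edge is never adjacent to an untouched edge of $\Pi$. So the route consists of $2k$ distinct proper one-edge recolorings. The factor $2k$ from Cauchy–Schwarz cancels the weight $1/|\Pi|$, up to a constant. It remains to show that the expected number of routes using a given recoloring $\tau\to\tau'$ of an edge $e$ is $O(\kappa^3)$.

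For such a route, let $J$ be the set of edges parked in $\tau$ or in $\tau'$. Then $e\in J$ and $j=|J|\le3$. The pair $p$ contains $\tau_e$ or $\tau'_e$, so there are at most $2q$ choices for $p$.

To recover $\Pi$, start from $e$ and follow edges whose color in $\tau$ lies in $p$. This never leaves $\Pi$. If it stops before exhausting $\Pi$, there is a new edge of $J$ at one of the two ends of the path found so far. Choose that edge, in at most $2d$ ways, and continue. This gives at most $(2d)^{j-1}$ choices for $(\Pi,J)$, and then two choices for $\sigma$.

The transition prescribes the parking colors of all $j$ edges of $J$. Those colors are chosen with probability at most $(2/m)^j$. The expected number of routes is therefore at most
$$\sum_{j=1}^3 2(2q)^j(2/m)^j\lesssim\kappa^3 .$$
This proves (10). ∎

### 3.4 Comparing the energies

Put $R=[K,H]_0+[H,H]_0$. Both summands are nonnegative by (4).

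**Lemma 5.** For every $f$,
$$\kappa\,\mathcal E_K+\mathcal E_H\lesssim\kappa^4\,\mathcal E_L+\frac{\kappa^3}{q^2}R .$$

*Proof.* Averaging (6) over $e\in\Pi$ gives, for every $g$,
$$\|g\|^2\lesssim\frac\kappa q\langle\bar s_{p,\Pi},g^2\rangle+\frac\kappa{q^2}h_p(g). \tag{11}$$

Multiplication by $\sqrt{\bar s_{p,\Pi}}$ commutes with every $D_{p,\Pi'}$. Therefore
$$\langle\bar s_{p,\Pi},(\widetilde D_{p,\Pi}f)^2\rangle\le\langle\bar s_{p,\Pi},(D_{p,\Pi}f)^2\rangle .$$
Apply (11) to $g=\widetilde D_{p,\Pi}f$ and sum over $p$ and $\Pi$. By (4) and (9),
$$\mathcal E_H\lesssim\kappa\,\mathcal E_K+\frac\kappa{q^2}[H,H]_0 . \tag{12}$$

To bound $\mathcal E_K$, split the components at length $k_0=C_2\kappa$, where $C_2$ is an absolute constant. For long components, apply (11) to $g=D_{p,\Pi}f$. By (4) and (9),
$$\sum_{p,\ |\Pi|>k_0}\frac{\|D_{p,\Pi}f\|^2}{|\Pi|}\le O\Big(\frac\kappa{k_0}\Big)\mathcal E_K+O\Big(\frac\kappa{q^2}\Big)[K,H]_0 .$$
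Choose $C_2$ so that the first term is at most $\mathcal E_K/2$.

Since $m\gtrsim C_0\kappa^2$, we have $k_02^{-m}\le1/2$ when $C_0$ is large. For $|\Pi|\le k_0$, sum (5) over $e\in\Pi$ and rearrange to get
$$\|g\|^2\le2\|g\mathbf 1_{F_{p,\Pi}}\|^2+O(\kappa^2/q^2)\,h_p(g).$$
Taking $g=D_{p,\Pi}f$ and using (10), we get
$$\sum_{p,\ |\Pi|\le k_0}\frac{\|D_{p,\Pi}f\|^2}{|\Pi|}\lesssim\kappa^3\mathcal E_L+\frac{\kappa^2}{q^2}[K,H]_0 .$$

Adding the long and short parts gives $\mathcal E_K\lesssim\kappa^3\mathcal E_L+\kappa^2q^{-2}[K,H]_0$. Together with (12), this proves the lemma. ∎

### 3.5 The Bochner inequality

Define
$$B_p=L_p+\frac1qK_p,\qquad A_p=B_p+\frac1qH_p,$$
so that $A=L+(K+H)/q$.

**Lemma 6.** For every $f$,
$$\|Af\|^2\gtrsim\frac q\kappa\,\mathcal E_L+\frac1q(\mathcal E_K+\mathcal E_H).$$

*Proof.*

**Step 1: grouping by color.** For a color $a$, put $X^a=\sum_{p\ni a}X_p$. For every family $(X_p)$,
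$$\sum_a\|X^af\|^2=[X,X]_1+2[X,X]_2 .$$
Hence
$$\|Af\|^2=[A,A]_0+\sum_a\|A^af\|^2-[A,A]_2 .$$
We estimate the three terms in turn.

Every term in the expansion of $[A,A]_0$ is nonnegative by commutation. So
$$[A,A]_0\ge\frac1q[L,H]_0+\frac1{q^2}R .$$

By Cauchy–Schwarz, $\sum_a\|H^af\|^2\le2(q-1)\mathcal E_H$. Using $\|v+w\|^2\ge\frac12\|v\|^2-\|w\|^2$, we get
$$\sum_a\|A^af\|^2\ge\frac12[B,B]_1+[B,B]_2-\frac{2(q-1)}{q^2}\mathcal E_H .$$

Since $H_pB_p=B_p$ and $H_p^2=H_p$,
$$[A,A]_2=[B,B]_2+\frac2q\mathcal E_B+\frac1{q^2}\mathcal E_H .$$

The terms $[B,B]_2$ cancel, leaving
$$\|Af\|^2\ge\frac1q[L,H]_0+\frac R{q^2}+\frac12[B,B]_1-\frac2q(\mathcal E_B+\mathcal E_H). \tag{13}$$
It remains to bound
$$[B,B]_1=[L,L]_1+\frac2q[L,K]_1+\frac1{q^2}[K,K]_1 .$$
Expand each bracket into terms $\langle D_{p,\Pi}f,D_{p',\Pi'}f\rangle$. The terms with $\Pi$ and $\Pi'$ vertex-disjoint are nonnegative, and we discard them.

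**Step 2: terms involving $K$.** Fix $\sigma$. Say that its components $(p,\Pi)$ and $(p',\Pi')$ *touch* if $|p\cap p'|=1$ and they share a vertex. The component $\Pi$ has at most $2|\Pi|$ vertices. There are fewer than $2q$ choices of $p'$, and each vertex lies in at most one $p'$-component. So $(p,\Pi)$ touches at most $4q|\Pi|$ components.

For any arrays $v,w$ indexed by the components of $\sigma$, Cauchy–Schwarz over ordered touching pairs gives
$$\sum_{\rm touching}\frac{|v_{p,\Pi}|}{|\Pi|}\,\frac{|w_{p',\Pi'}|}{|\Pi'|}\le4q\Big(\sum_{p,\Pi}\frac{v_{p,\Pi}^2}{|\Pi|}\Big)^{1/2}\Big(\sum_{p,\Pi}\frac{w_{p,\Pi}^2}{|\Pi|}\Big)^{1/2}.$$
Take $w_{p,\Pi}=D_{p,\Pi}f(\sigma)$. Let $v$ be either $w$ or its restriction to one-edge components. Summing over $\sigma$ gives
$$[K,K]_1\ge-4q\,\mathcal E_K,\qquad [L,K]_1\ge-4q\sqrt{\mathcal E_L\mathcal E_K}. \tag{14}$$

**Step 3: the one-edge terms.** The remaining terms of $[L,L]_1$ are those in (1) and the collision terms in (2). Each edge has two ends, so
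$$[L,L]_1\ge\frac12\sum_{p,e}\langle s_{p,e},(D_{p,e}f)^2\rangle-2\mathcal E_L .$$
Apply (6) to each $g=D_{p,e}f$ and use (4). For an absolute constant $\gamma_1>0$,
$$[L,L]_1\ge\Big(\frac{\gamma_1q}\kappa-2\Big)\mathcal E_L-\frac1{2q}[L,H]_0 . \tag{15}$$

**Step 4: absorbing the errors.** Substitute (14) and (15) into (13), and use
$$8\sqrt{\mathcal E_L\mathcal E_K}\le\frac{\gamma_1q}{2\kappa}\mathcal E_L+\frac{32\kappa}{\gamma_1q}\mathcal E_K .$$
The coefficient of $[L,H]_0$ stays positive, so we may drop that term. For large $C_0$ we obtain
$$\|Af\|^2\ge W-O\Big(\frac{\kappa\mathcal E_K+\mathcal E_H}q\Big),\qquad\text{where } W=\frac{\gamma_1q}{8\kappa}\mathcal E_L+\frac R{q^2}.$$
By Lemma 5 and (3),
$$\frac{\kappa\mathcal E_K+\mathcal E_H}q\lesssim\Big(\frac{\kappa^5}{q^2}+\frac{\kappa^3}q\Big)W\lesssim\frac W{C_0}. \tag{16}$$
Thus $\|Af\|^2\ge W/2$ for large $C_0$. The definition of $W$ and (16) now give the lemma. ∎

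### 3.6 The spectral gap and counting

Put $S=\sum_{p,\Pi}D_{p,\Pi}$. Then $L,K,H\preceq S$. Flip dynamics performs each possible switch with probability $1/(2nq)$, so $S=nq(I-P_{\rm flip})$.

By fact (A), the kernel of the operator $A$ consists of the constants. Given $f$ of mean zero, write $f=A\varphi$. Lemma 6 applied to $\varphi$ gives
$$\langle\varphi,L\varphi\rangle\lesssim\frac\kappa q\|f\|^2,\qquad\langle\varphi,(K+H)\varphi\rangle\lesssim q\|f\|^2 .$$
By Cauchy–Schwarz for positive semidefinite forms,
$$\|f\|^2=\langle f,L\varphi\rangle+\frac1q\langle f,(K+H)\varphi\rangle\lesssim\sqrt{\frac\kappa q}\ \langle f,Sf\rangle^{1/2}\,\|f\| .$$
Therefore $\|f\|^2\lesssim\kappa n\,\langle f,(I-P_{\rm flip})f\rangle$, which is the claimed gap. The mixing bound follows because $\kappa=O(d^{1/3})$. Fact (A) supplies a starting coloring in polynomial time.

For counting, we use the standard product estimator [9, 12]. Add the edges of $G$ one at a time. Every intermediate graph $G'$ satisfies the hypothesis of the theorem. Adding an edge $xy$ multiplies the number of colorings by the mean of $|M_x\cap M_y|$ over colorings of $G'$. This variable is at most $q$, and its mean is $\gtrsim q/\kappa$ by (6) with $g=1$. Hence polynomially many approximate samples estimate each of the $n$ ratios to relative error $O(\delta/n)$, with high probability. Their product is an FPRAS. ∎

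## 4. Proof of Theorem 2

Here we again keep the nonnegative commuting terms, but we use only one-edge moves. As before, $L=\sum_{p,e}D_{p,e}$. The hypothesis says that $d_x+d_y\le q$ for every edge $xy$, and that $q$ is large.

The gap of $n(I-P_{\rm GL})$ is the minimum of the corresponding gaps over the components of $G$. So assume that $G$ is connected.

If some vertex has degree $q-1$, then $G$ is a star. Appending the missing color identifies its colorings with $S_q$, and
$$2n(I-P_{\rm GL})=\sum_{i=2}^q\big(I-(1\ i)\big).$$
By facts (B) and (C), the gap of $P_{\rm GL}$ is then at least $1/(2n)$. From now on, all degrees are at most $q-2$.

For an edge $e=xy$, let $\rho_e$ count the colors other than $\sigma_e$ that are present at both ends. The number of colors available to $e$ is
$$\ell_e=|M_x\cap M_y|+1=q-d_x-d_y+2+\rho_e\ \ge\ 2 . \tag{17}$$
In particular, every edge can always be recolored. We will prove
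$$\|Lf\|^2\ge\frac1{12}\sum_{p,e}\langle\ell_e,(D_{p,e}f)^2\rangle\qquad\text{for all }f. \tag{18}$$

This implies the theorem. Indeed,
$$n\langle f,(I-P_{\rm GL})f\rangle=2\sum_{p,e}\langle\ell_e^{-1},(D_{p,e}f)^2\rangle .$$
If $f$ has mean zero, fact (B) lets us write $f=L\varphi$. Cauchy–Schwarz and (18) for $\varphi$ give
$$\|f\|^2=\sum_{p,e}\langle D_{p,e}f,D_{p,e}\varphi\rangle\le\Big(\frac n2\langle f,(I-P_{\rm GL})f\rangle\Big)^{1/2}\big(12\|f\|^2\big)^{1/2}.$$
So the gap is at least $1/(6n)$.

### 4.1 The expansion

Let $\Omega_{p,e}$ be the set of colorings in which $\{e\}$ is a $p$-component. It contains the support of $D_{p,e}f$, and on it $\ell_e=s_{p,e}+2$.

An *internal move* is a recoloring of an edge other than $e$ that starts and ends in $\Omega_{p,e}$. Every legal recoloring of an edge disjoint from $e$ preserves $\Omega_{p,e}$. An internal move at an edge adjacent to $e$ uses a pair disjoint from $p$. Let $\mathcal D_{p,e}(g)$ be the sum of $(g(\sigma)-g(\tau))^2$ over undirected internal moves.

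Expand $\|Lf\|^2$ into terms $\langle D_{p,e}f,D_{p',e'}f\rangle$.

* By (1), the terms with $e=e'$ sum to $\frac12\sum_{p,e}\langle\ell_e,(D_{p,e}f)^2\rangle$.
* If $e\ne e'$ and either the edges or the pairs are disjoint, the term equals $\|D_{p',e'}D_{p,e}f\|^2$. For fixed $(p,e)$, these terms sum to at least $\frac12\mathcal D_{p,e}(D_{p,e}f)$.
* The rest are collision terms.

Thus
$$2\|Lf\|^2\ge\sum_{p,e}\Big(\mathcal D_{p,e}(D_{p,e}f)+\langle\ell_e,(D_{p,e}f)^2\rangle\Big)+2\sum_{\sigma,v,c}\ \sum_{\substack{e,e'\ni v\\ e\ne e'}}u_{e,c}u_{e',c}. \tag{19}$$

### 4.2 Rare sets

Fix $p$ and $e=xy$ with $d_x\ge d_y$. Call a set $\mathcal B\subseteq\Omega_{p,e}$ *rare* if
$$\|g\mathbf 1_{\mathcal B}\|^2\le O(q^{-1/2})\big(\mathcal D_{p,e}(g)+\|g\|^2\big)\qquad\text{for all }g .$$
A union of boundedly many rare sets is rare.

Suppose we designate at least $\alpha$ internal moves from each state of $\mathcal B$, so that each coloring is the target of at most $\beta\ge1$ designated moves. Summing $g(\sigma)^2\le2(g(\sigma)-g(\tau))^2+2g(\tau)^2$ over these moves gives
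$$\alpha\|g\mathbf 1_{\mathcal B}\|^2\le4\mathcal D_{p,e}(g)+2\beta\|g\|^2 .$$
So $\mathcal B$ is rare if $\beta/\alpha=O(q^{-1/2})$.

**Lemma 7.** The set of $\sigma\in\Omega_{p,e}$ with $\ell_e<\min\{5,\,q-d_x+1\}$ is rare.

*Proof.* Put $U=M_x\setminus M_y$. Then $U\cap p=\emptyset$ and $\ell_e=q-d_x+1-|U|$. On the set in question, $U\ne\emptyset$, and (17) gives $\rho_e\le2$ and $d_x\ge q/2-1$. Let $t$ count the neighbors of $x$ that miss some color of $U$. We split the set in two.

*Case $t\ge\sqrt q$.* For all but at most two of these neighbors $z$, the color of $xz$ lies in $M_y$. For each such $z$, designate a recoloring of $xz$ with a color of $U\cap M_z$. This gives $\alpha\ge\sqrt q-2$.

In the target, $\rho_e\le3$ and $|M_x\cap M_y|\le4$. The new color is one of those counted by $\rho_e$, and it identifies the edge $xz$. The old color lies in $M_x\cap M_y$. So $\beta\le12$.

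*Case $t<\sqrt q$.* Let $c=\min U$. At least $d_x-1-\sqrt q$ neighbors $z\ne y$ of $x$ see every color of $U$. Each has an edge $zw$ of color $c$. Here $w\ne x$, and $w=y$ for at most one $z$. So there are $\gtrsim q$ such edges disjoint from $e$. Designate one legal recoloring of each. The new color was missing at $z$, so it lies outside $U$.

The target has the same $U$, and so determines $c$. In the target, $z$ is one of at most $\sqrt q+2$ neighbors of $x$ that miss a color of $U$. The number of edges at $z$ with colors outside $U$ is
$$d_z-|U|+1\le q-d_x-|U|+1=\ell_e\le4 .$$
Hence $\beta\le4(\sqrt q+2)$. ∎

Call a vertex *heavy* if its degree is at least $q-100$. Its neighbors have degree at most $100$. For large $q$, no two heavy vertices are adjacent.

**Lemma 8.** Suppose $x$ is heavy, $x'\ne x$ is a heavy neighbor of $y$, and $a\in p$. Then the set of $\sigma\in\Omega_{p,e}$ with $a\in M_{x'}$ is rare.

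*Proof.* Let $Z$ be the set of neighbors of $x'$ other than $y$. Then $x\notin Z$ and $|Z|\ge q-101$. Let $t$ count the vertices of $Z$ that miss $a$.

If $t\ge\sqrt q$, designate the recoloring of $x'z$ with $a$ for each of these vertices $z$. The target determines the recolored edge. Its old color is one of the at most $100$ colors missing at $x'$. Thus $\alpha\ge\sqrt q$ and $\beta\le100$.

If $t<\sqrt q$, then $\gtrsim q$ edges of color $a$ meet $Z$. They are disjoint from $e$, because $\{e\}$ is a $p$-component. Designate one legal recoloring of each. In the target, the recolored edge meets one of at most $\sqrt q+2$ vertices of $Z$ that miss $a$. Each of these has degree at most $100$, so $\beta=O(\sqrt q)$. ∎

### 4.3 Charging the collisions

We bound the last sum in (19) from below by
$$-\sum_{p,e}\langle w_{p,e},(D_{p,e}f)^2\rangle ,$$
where the *charge* $w_{p,e}(\sigma)$ is collected from the two ends of $e$ as follows.

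* At a vertex of degree at least $4$, use (2). This charges each legal recoloring $2$.
* At a vertex $v$ of degree at most $3$, treat each unordered pair of edges $e=vz$, $e'=vz'$ separately. It contributes $4uu'$, where $u=u_{e,c}$ and $u'=u_{e',c}$. No charge is needed unless both recolorings are legal. If exactly one of $z,z'$ is heavy, say $z$, use $4uu'\ge-\frac15u^2-20u'^2$. Otherwise use $4uu'\ge-2u^2-2u'^2$.

Each end charges at most $40$, so $w_{p,e}\le80$. We claim that $w_{p,e}\le\frac45\ell_e$ outside a rare set. Write $e=xy$ with $d_x\ge d_y$.

1. Suppose $d_y\ge4$. Then $w_{p,e}\le4$. Since $q-d_x\ge4$, Lemma 7 gives $\ell_e\ge5$ outside a rare set.
2. Suppose $d_y\le3$ and $x$ is not heavy. Then (17) gives $\ell_e\ge100$.
3. Suppose $d_y\le3$ and $x$ is heavy. The charge at $x$ is $2$. By Lemma 8, outside a rare set there is no collision with an edge joining $y$ to another heavy vertex. The charge at $y$ is then at most $2/5$, so $w_{p,e}\le12/5$. Since $d_x\le q-2$, Lemma 7 gives $\ell_e\ge3$ outside a rare set.

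This proves the claim. With $g=D_{p,e}f$, the contribution of $(p,e)$ to (19), after charging, is at least
$$\mathcal D_{p,e}(g)+\frac15\langle\ell_e,g^2\rangle-O(q^{-1/2})\big(\mathcal D_{p,e}(g)+\|g\|^2\big).$$
For $q\ge q_0$, this is at least $\frac16\langle\ell_e,g^2\rangle$. Summing over $(p,e)$ proves (18), and hence Theorem 2. ∎
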